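\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[The method of moments for polynomial images]{The method of moments for polynomial images of Gaussian and log-concave product measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moments of order at most $k$ of the standard Gaussian measure determine the distribution function of every polynomial of degree $d$ up to an error $Cd\ln(2d)/\sqrt{k}$, whatever the number of variables. The same holds for every log-concave product measure, with $k$-dimensional coordinate marginals in place of moments. Both estimates are sharp up to the factor $\ln(2d)$. Thus, accuracy $\varepsilon$ is reached for $k$ of order $d^2\ln^2(2d)\,\varepsilon^{-2}$, while the earlier Gaussian bound was doubly exponential in $d$.
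\end{abstract}

\maketitle

\section*{Introduction}

Much of the theory of polynomials in many random variables is devoted to estimates for the image measure $\mu\circ f^{-1}$ that involve the degree $d$ of $f$, but not the dimension. For log-concave $\mu$ such estimates are known for moments and small values \cite{Bobk,CW}, and for the smoothness of the density \cite{Kos,Kos25,KZ}. Kosov \cite{Kos} used the latter to show that two such distributions which are close in a weak metric are also close in variation. This leaves the problem of establishing closeness in the first place. The classical tool is the method of moments, but the moments of $f$ do not suffice: already the cube of a Gaussian variable is not determined by its moments \cite{Berg}. In this paper we ask how accurately $\mu\circ f^{-1}$ is determined by the low order moments, or by the low-dimensional marginals, of the measure $\mu$ itself.

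We consider pairs of probability measures $\mu,\nu$ on $\mathbb R^n$ of two types.

\smallskip
(G) $\mu$ is the standard Gaussian measure, and $\nu$ has the same mixed moments of order at most $k$.

(P) $\mu$ is a product of arbitrary one-dimensional measures with log-concave densities, and $\nu$ has the same marginal on every set of at most $k$ coordinates.
\smallskip

Nothing else is assumed about $\nu$; in case (G) it may be discrete. Our main result (Theorem \ref{main}) is that, in both cases, every polynomial $f$ of degree at most $d$ satisfies
\begin{equation}\label{intro}
\sup_{t\in\mathbb R}\bigl|\nu(f\le t)-\mu(f\le t)\bigr|\le \frac{C\,d\ln(2d)}{\sqrt k}
\end{equation}
with an absolute constant $C$. The left-hand side can be of order $\min\{1,d/\sqrt k\}$ (Proposition \ref{sharp}). So the rate in $k$ is optimal for every degree, and the dependence on the degree is optimal up to the logarithm.

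For $d=1$, case (G) follows from the Chebyshev--Markov inequalities \cite{Akh}, and linear forms in $k$-wise independent variables were treated in \cite{DGJSV,GOWZ}. For higher degrees, finding the least $k=k(d,\varepsilon)$ for which $k$-wise independent Gaussian variables give accuracy $\varepsilon$ is a well-known problem in the theory of pseudorandomness, see the list \cite{OD}. Diakonikolas, Kane, and Nelson \cite{DKN} obtained a bound polynomial in $1/\varepsilon$ for $d=2$. For general $d$, the best estimates known to us are those of Kane \cite{KaneK}:
$$
c\,d^2\varepsilon^{-2}\le k(d,\varepsilon)\le C(d)\,\varepsilon^{-2^{O(d)}}.
$$
His upper bound was carried over to matching moments by Slot, Tiegel, and Wiedmer \cite{STW}. Polynomial dependence on $d$ was achieved in \cite{OST,KM} for specially constructed vectors, namely normalized sums of many independent $k$-wise independent vectors. Estimate \eqref{intro} applies to all of them and gives
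$$
k(d,\varepsilon)\le C\,d^2\ln^2(2d)\,\varepsilon^{-2}.
$$
As consequences we obtain similar estimates for polynomial mappings and for the uniform distributions on spheres, balls, and simplices, one-sided polynomial approximations, and an estimate in total variation (Corollaries \ref{joint}--\ref{tv}). We do not know whether the logarithm can be removed. Our argument does not cover general non-product log-concave measures or the discrete cube.

Let us describe the plan of the paper. Section~1 collects notation and known facts. In Section~2 we replace the sign of $f$ by $f/\sqrt G$, where $G$ is a majorant of $f^2$, and reduce \eqref{intro} to approximation of the powers of $G$ with respect to the measure $\mu$ alone. The starting point, familiar from determinacy criteria in the moment problem \cite{Akh}, is that the relative error $Gq-1$ of an approximation $q\approx 1/G$ has low degree, so its norms in $L^2(\mu)$ and $L^2(\nu)$ coincide. A contour integral in the exponent leads from integer powers of $G$ to the square root. Relative errors require weighted estimates, which we obtain in Section~3 from the finite speed of propagation of waves, following the approach to spectral multipliers of Cheeger, Gromov, and Taylor \cite{CGT}. In Section~4 we construct $G$ from all derivatives of $f$. Regularization by higher derivatives and restriction to random circles are ideas from \cite{KaneS,KaneP,KM}; we adapt them to log-concave factors. Section~5 contains the main results.

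\section{Preliminaries}

The letters $c,C$ denote positive absolute constants, which may change from line to line, and $A\asymp B$ means $cB\le A\le CB$. The norm in $L^p(\mu)$ is denoted by $\|\cdot\|_p$. Throughout, $d$ and $k$ are positive integers, and $f$ is real. The Kolmogorov distance ${\rm d_K}$ between probability measures on the line is the uniform distance between their distribution functions. It is lower semicontinuous under weak convergence.

A pair $(\mu,\nu)$ of type (G) or (P) will be called \emph{$k$-matched}. In case (G), let $\mathcal A_m$ be the space of complex polynomials of degree at most $m$. In case (P), let $\mathcal A_m$ be the linear span of the complex Borel functions in $L^2(\mu)$ that depend on at most $m$ coordinates. In both cases
\begin{equation}\label{match}
\int g_1g_2\,d\nu=\int g_1g_2\,d\mu\qquad\forall\, g_1,g_2\in\mathcal A_{k/2}.
\end{equation}
In particular, an element of $\mathcal A_{k/2}$ has the same norm in $L^2(\mu)$ and $L^2(\nu)$, and its values $\mu$-a.e. determine it $\nu$-a.e.

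For a product measure, let $\mathbb E_i$ denote integration in the $i$-th variable. Recall the orthogonal Hoeffding decomposition
$$
g=\sum_{B\subset\{1,\ldots,n\}}g_B,\qquad g_B=\prod_{i\in B}(1-\mathbb E_i)\prod_{i\notin B}\mathbb E_i\,g.
$$
It shows that $\sum_i\|f-\mathbb E_if\|_2^2\le d\|f\|_2^2$ for polynomials of degree at most $d$.

If $\varkappa$ is a probability measure on $\mathbb R^n$ with a positive continuous density, let $L$ be the nonnegative self-adjoint operator in $L^2(\varkappa)$ associated with the form $\int|\nabla u|^2d\varkappa$ on the Sobolev space $H^1(\varkappa)$. We use two standard examples. For the Gaussian measure, $L$ is the Ornstein--Uhlenbeck operator, and the spectral subspace $\{L\le m\}$ consists of the polynomials of degree at most $m$. For the product of the measures $\frac12e^{-|y|}dy$, each of which has spectral gap $1/4$, the operator $L$ commutes with the Hoeffding projections, and $L\ge|B|/4$ on the range of $g\mapsto g_B$. Hence the elements of $\{L\le m\}$ are sums of functions of at most $4m$ coordinates.

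We need three known theorems. In them $\mu$ is any log-concave probability measure on $\mathbb R^n$, and $f,g$ are polynomials of degree at most $d$.

\begin{theorem}[see \cite{Bobk,CW}]\label{moments}
For $p\ge2$ one has $\|f\|_p\le(Cpd)^d\|f\|_2$.
\end{theorem}

\begin{theorem}[see {\cite[Theorem 8]{CW}}]\label{cw}
If $\|f\|_2=1$, then $\mu(|f|\le t)\le Cd\,t^{1/d}$ for all $t>0$.
\end{theorem}

The last theorem is used only in Corollary \ref{tv}. In it $\|\cdot\|_{\rm FM}$ is the Fortet--Mourier norm, defined by test functions $\varphi$ with $|\varphi|\le1$ and $|\varphi'|\le1$.

\begin{theorem}[see \cite{Kos}]\label{kosov}
If $f$ and $g$ have unit variance, then
$$
\|\mu\circ f^{-1}-\mu\circ g^{-1}\|_{\rm TV}\le C(d)\|\mu\circ f^{-1}-\mu\circ g^{-1}\|_{\rm FM}^{1/(d+1)}.
$$
\end{theorem}

\section{A sufficient condition for closeness of distribution functions}

In the next lemma one should think of $q_\zeta$ as a low degree approximation of $G^{-\zeta}$. The conclusion is quadratic in the error of approximation, which is what produces the optimal rate in $k$.

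\begin{lemma}\label{reduction}
Let $(\mu,\nu)$ be a $k$-matched pair. Let $f,G$ be real Borel functions, defined $(\mu+\nu)$-a.e., with $G\ge f^2$ and $\inf G>0$, and set $b=1-f^2/G$. Let $\zeta\mapsto q_\zeta\in L^2(\mu+\nu)$ be entire and bounded in the strip $0\le{\rm Re}\,\zeta\le2$. Assume that for all real $\tau$ the functions
$$
v=Gq_1-1,\quad v_\tau=G^2q_{2+i\tau}-q_{i\tau},\quad p=(G-f^2)q_1,\quad p_\tau=fGq_{3/2+i\tau}
$$
belong to $\mathcal A_{k/2}$, and that $\|v\|_2\le\delta$ and $\|v_\tau\|_2\le(1+|\tau|)\delta$. Then
$$
|\nu(f\le0)-\mu(f\le0)|\le\int b\,d\mu+C\delta^2.
$$
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm in $L^2(\mu+\nu)$. By \eqref{match}, it equals $\sqrt2\,\|\cdot\|_2$ on $\mathcal A_{k/2}$. Fix a real $s$ and set $z=3/2+is$. The function
$$
H_s(\zeta)=\frac\pi2\Bigl(\cot\frac{\pi(\zeta-z)}2-\cot\frac{\pi(\zeta-1)}2\Bigr)
$$
has period $2$ and decays exponentially as $|{\rm Im}\,\zeta|\to\infty$. Its poles in the strip are $z$ and $1$, with residues $1$ and $-1$. The kernel $K_s(\tau)=H_s(i\tau)/(2\pi)$ satisfies
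$$
|K_s(\tau)|\le C\min\{1,e^{\pi(|s|-|\tau|)}\}.
$$
Integrating $H_s(\zeta)G^\zeta q_\zeta$ over the boundary of the strip, we get
$$
G^zq_z-Gq_1=\int_{\mathbb R}G^{i\tau}v_\tau K_s(\tau)\,d\tau.
$$
Here the residue theorem is applied on each set $\{G\le M\}$, where $G^\zeta q_\zeta$ is a bounded holomorphic $L^2$-valued function in the strip. Since the integral converges absolutely in $L^2(\mu+\nu)$, the identity holds $(\mu+\nu)$-a.e.

Let $h_s=fG^{-1/2-is}$, so that $|h_s|\le1$. Multiplication by $h_s$ gives
\begin{equation}\label{identity}
p_s-h_s=h_sv+\int_{\mathbb R}h_{s-\tau}v_\tau K_s(\tau)\,d\tau.
\end{equation}
We use this identity twice. First, it implies $\|p_s-h_s\|\le C(1+|s|)^2\delta$. Next, we take $s=0$ and integrate with respect to $\nu-\mu$. This signed measure annihilates $p_0$, $p_0v$, and $p_{-\tau}v_\tau$ by \eqref{match}. Therefore
$$
\Bigl|\int h_0\,d(\nu-\mu)\Bigr|\le\|h_0-p_0\|\,\|v\|+\int_{\mathbb R}\|h_{-\tau}-p_{-\tau}\|\,\|v_\tau\|\,|K_0(\tau)|\,d\tau\le C\delta^2.
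$$
Similarly, $p-b=bv$ and $0\le b\le1$, whence
$$
\Bigl|\int b\,d(\nu-\mu)\Bigr|=\Bigl|\int(b-p)v\,d(\nu-\mu)\Bigr|\le\|v\|^2\le2\delta^2.
$$
It remains to integrate, with respect to both measures, the pointwise bound
$$
\Bigl|{\rm I}_{\{f\le0\}}-\frac{1-h_0}2\Bigr|=\frac{1-|h_0|}2\le\frac{1-h_0^2}2=\frac b2.\qedhere
$$
\end{proof}

\section{Weighted estimates for spectral multipliers}

The functions $q_\zeta$ will be obtained by averaging solutions of the wave equation in time. The first lemma controls one such solution in a weighted norm, and the second provides the averaging kernel. For a continuous function $w\ge0$ on $\mathbb R^n$ set
$$
w^{[r]}(y)=\max_{|y'-y|\le r}w(y').
$$

\begin{lemma}\label{wave}
Let $\varkappa$ and $L$ be as in Section~{\rm1}. For every $u\in H^1(\varkappa)$, every continuous $w\ge0$, and every $r\ge0$,
$$
\int\bigl|u-\cos(r\sqrt L)u\bigr|^2w\,d\varkappa\le r^2\int|\nabla u|^2w^{[r]}\,d\varkappa.
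$$
\end{lemma}

\begin{proof}
By monotone approximation from below we may assume that $w$ is bounded and Lipschitz, and then, by density, that $u$ is in the domain of $L$. The function $U(s)=\cos(s\sqrt L)u$ is of class $C^2$ with values in $L^2(\varkappa)$ and of class $C^1$ with values in $H^1(\varkappa)$, and $\ddot U=-LU$.

For $0\le s\le r$ let $W(s,y)=w^{[r-s]}(y)$. This function is bounded and Lipschitz, and $W(s+h,y')\le W(s,y)$ whenever $|y'-y|\le h$. Hence $\dot W+|\nabla W|\le0$ a.e. For almost all $s$,
$$
\frac d{ds}\int W\bigl(|\dot U|^2+|\nabla U|^2\bigr)d\varkappa
=\int\Bigl[\dot W\bigl(|\dot U|^2+|\nabla U|^2\bigr)-2\,{\rm Re}\bigl(\overline{\dot U}\,\nabla W\cdot\nabla U\bigr)\Bigr]d\varkappa\le0.
$$
Since $\dot U(0)=0$, this gives $\int|\dot U(r)|^2w\,d\varkappa\le\int|\nabla u|^2w^{[r]}d\varkappa$. The right-hand side is nondecreasing in $r$, so the lemma follows by integration in time.
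\end{proof}

The next construction is a quantitative form of that of Ingham \cite{Ing}.

\begin{lemma}\label{kernel}
Let $\omega\ge0$ be nondecreasing on $[0,\infty)$ and let $M=\int_1^\infty\omega(t)t^{-2}dt<\infty$. There is an even probability density $\varphi$, decaying faster than any power, whose Fourier transform vanishes outside $[-C(1+M),C(1+M)]$ and which satisfies
$$
\int_{\mathbb R}|t|e^{\omega(|t|)}\varphi(t)\,dt\le e^{\omega(1)}+C.
$$
\end{lemma}

\begin{proof}
For $j\ge0$ set $a_j=e\,2^{-j}$ and $n_j=\lceil\omega(2^{j+1})+2j+M+1\rceil$, and let
$$
\varphi_0(t)=\prod_{j\ge0}\Bigl(\frac{\sin a_jt}{a_jt}\Bigr)^{2n_j},\qquad K=2\sum_{j\ge0}n_ja_j.
$$
Since $\omega(2^{j+1})2^{-j-2}\le\int_{2^{j+1}}^{2^{j+2}}\omega(t)t^{-2}dt$, we have $K\le C(1+M)$. The function $\varphi_0$ decays faster than any power, and its Fourier transform vanishes outside $[-K,K]$. It is nonnegative and $K$-Lipschitz with $\varphi_0(0)=1$, so $\int\varphi_0\ge1/K$. Let $\varphi=\varphi_0/\int\varphi_0$. For $2^j\le|t|\le2^{j+1}$,
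$$
e^{\omega(|t|)}\varphi(t)\le Ke^{\omega(2^{j+1})-2n_j}\le Ke^{-2M-4j}\le Ce^{-4j}.
$$
Thus the set $|t|\ge1$ contributes at most $C$ to the integral, and the set $|t|\le1$ contributes at most $e^{\omega(1)}$.
\end{proof}

\section{Verification of the sufficient condition}

We need a majorant $G$ that is close to $f^2$ with high probability, but whose logarithm varies at a controlled rate everywhere. We first introduce a local scale $\sigma$ for a one-dimensional log-concave measure, together with a random periodic motion that preserves the measure and has speed of order $\sigma$.

\begin{lemma}\label{scale}
Let $\mu_1$ be a probability measure on the line with a log-concave density $\rho$, median $0$, and $\rho(0)=1/2$. Let $J$ be the interior of its support, and let $T\colon\mathbb R\to J$ be the increasing map that takes $\frac12e^{-|y|}dy$ to $\mu_1$. There are a smooth function $\sigma>0$ on $J$ and a stationary process $x(\theta)$ with $x(0)\sim\mu_1$, whose paths are trigonometric polynomials of degree at most one, such that

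{\rm(i)} $T'\asymp\sigma\circ T$, $e^{-2|y|}\le T'(y)\le1$, and $|\sigma'|\le C$;

{\rm(ii)} given $x(0)=x$, the velocity $\xi=\dot x(0)$ is symmetric, its second moment is at least $c\sigma(x)^2$, and its fourth moment is at most $C\sigma(x)^4$;

{\rm(iii)} along every path, $s(\theta)=\sigma(x(\theta))$ extends holomorphically to $|{\rm Im}\,\theta|\le1$, and $|s|\le C\min_{\mathbb R}s$ there.
\end{lemma}

\begin{proof}
Let $p=p(x)$ be the distribution function. Set $\sigma_0=\min\{p,1-p\}/\rho$ on $J$ and $\sigma_0=0$ outside $J$. Then $T'=\sigma_0\circ T$. Write $\rho=\mathcal I(p)$. The positive function $\mathcal I$ on $(0,1)$ is concave, because $\mathcal I'(p)=\rho'/\rho$ is nonincreasing. Hence
$$
\mathcal I(p)\ge\min\{p,1-p\},\qquad|\mathcal I'(p)|\le\frac{\mathcal I(p)}{\min\{p,1-p\}}.
$$
It follows that $\sigma_0\le1=\sigma_0(0)$ and $|\sigma_0'|\le2$ a.e. on $J$, which gives $e^{-2|y|}\le T'\le1$. At a finite endpoint of $J$ the integral of $1/\sigma_0$ diverges, so $\sigma_0$ tends to zero there. Thus $\sigma_0$ is $2$-Lipschitz on $\mathbb R$.

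Define
$$
\sigma(z)=\Bigl(\int_{\mathbb R}\frac{dt}{(z-t)^2+\sigma_0(t)^2}\Bigr)^{-1}.
$$
For $x\in J$ we have $(x-t)^2+\sigma_0(t)^2\asymp(x-t)^2+\sigma_0(x)^2$. If $z\in\mathbb C$ and $|z-x|\le c_0\sigma_0(x)$ with a small absolute $c_0\le1/2$, replacing $x$ by $z$ multiplies the denominator by a number within distance $1/2$ of $1$. So $\sigma$ is holomorphic on this disc, and $|\sigma(z)|\asymp\sigma_0(x)$ there. Together with Cauchy's estimate, this proves (i).

Let $c_1=c_0/2$. For fixed $\phi$, the map $a\mapsto x=a+c_1\sigma_0(a)\cos\phi$ is a bijection of $J$ with derivative in $[1/2,3/2]$. On the segment between $a$ and $x$ we have $\sigma_0\asymp\sigma_0(a)$, so $|T^{-1}(x)-T^{-1}(a)|\le C$. Since $\rho=e^{-|T^{-1}|}/(2\sigma_0)$, we get $\rho(x)\asymp\rho(a)$. Therefore the image of $\mu_1$ under this map has a density $\rho_\phi\asymp\rho$. Choose an absolute $\beta\in(0,1)$ with $\beta\rho_\phi\le\rho$ for all $\phi$. With probability $\beta$, let
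$$
x(\theta)=a+c_1\sigma_0(a)\cos(\theta+\phi),
$$
where $a\sim\mu_1$ and $\phi$ is independent and uniform on $[0,2\pi]$. Otherwise let $x(\theta)$ be a constant with density $(\rho-\beta\,\mathbb E_\phi\rho_\phi)/(1-\beta)$.

This process is stationary and $x(0)\sim\mu_1$. We always have $|\xi|\le C\sigma(x(0))$, and symmetry follows from the change $\phi\mapsto-\phi$. On the first event, $|\xi|\asymp\sigma(x(0))|\sin\phi|$, and the joint density of $(x(0),\phi)$ is at least $c\rho(x)$. This gives (ii). Finally, for $|{\rm Im}\,\theta|\le1$ a non-constant path stays in the disc $|z-a|\le c_0\sigma_0(a)$, which gives (iii).
\end{proof}

The following estimate is a vector form of the one underlying \cite{KaneS,KaneP}. Its proof is the classical argument for the weak type of the conjugate function.

\begin{lemma}\label{circle}
Let $P$ be a nowhere vanishing trigonometric polynomial of degree at most $N$ with values in a real Euclidean space. Then for every $\ell>0$
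$$
\int_0^{2\pi}\min\Bigl\{1,\frac{\ell^2|P'|^2}{|P|^2}\Bigr\}d\theta\le CN\ell.
$$
\end{lemma}

\begin{proof}
For a standard Gaussian vector $g$ and fixed $\theta$, the inequalities $|(P',g)|\ge|P'|/4$ and $|(P,g)|\le4|P|$ hold simultaneously with probability at least $1/2$. So it suffices to treat a real scalar $P\not\equiv0$, possibly with zeros.

By reflecting zeros in the unit circle, write $|P(\theta)|=|Q(e^{i\theta})|$, where $Q$ has degree at most $2N$ and no zeros in the open unit disc. Since ${\rm Re}\,\frac z{z-a}\le\frac12$ for $|z|<|a|$, the function $h=\ell(N-zQ'/Q)$ has nonnegative real part in the disc. Also, $h(0)=N\ell$, and ${\rm Im}\,h=\ell P'/P$ a.e. on the circle. Now apply the mean value property to the bounded harmonic function
$$
{\rm Re}\,\frac h{1+h}\ge\frac{|h|^2}{|1+h|^2}\ge\frac14\min\{1,|h|^2\}.\qedhere
$$
\end{proof}

We now treat both cases together. In case (P), normalize the factors of $\mu$ by affine changes of coordinates, take $T_i$, $\sigma_i$, and $x_i(\theta)$ from Lemma \ref{scale}, and let $\varkappa$ be the product of the measures $\frac12e^{-|y|}dy$. In case (G), let $\varkappa=\mu$, $T_i(y)=y$, $\sigma_i=1$, and $x_i(\theta)=X_i\cos\theta+Y_i\sin\theta$ with independent standard Gaussian $X_i,Y_i$. Properties (i)--(iii) hold in both cases. The processes $x_i$ are taken independent. We identify functions of $x$ with functions of $y$ by means of $x_i=T_i(y_i)$. \emph{The gradient $\nabla$ and the operation $w\mapsto w^{[r]}$ always refer to the variable $y$.}

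Fix a polynomial $f$ of degree at most $d$ with $\|f\|_2=1$, and fix $0<\ell\le1/d$. For an ordered tuple $I=(i_1,\ldots,i_j)$ of length $|I|=j\ge0$, let
$$
\sigma^I=\sigma_{i_1}(x_{i_1})\cdots\sigma_{i_j}(x_{i_j}),\qquad\partial_I=\partial_{x_{i_1}}\cdots\partial_{x_{i_j}},\qquad F_I=\ell^{|I|}\sigma^I\partial_If.
$$
The vector $F=(F_I)_{|I|\le d}$ does not vanish, because some derivative of $f$ is a nonzero constant. Set
$$
S=|F|^2-f^2,\qquad\eta=\ell^{d+1},\qquad G=\eta^2+|F|^2,\qquad b=1-f^2/G.
$$

\begin{lemma}\label{small}
One has $\int b\,d\mu\le Cd\ell$.
\end{lemma}

\begin{proof}
We have $b\le\eta^2/(\eta^2+f^2)+S/|F|^2$. By Theorem \ref{cw}, the integral of the first term is at most $\mu(|f|\le\ell^d)+\ell^2\le Cd\ell$.

For the second term, note that $S=\ell^2\sum_i\sigma_i^2|Z_i|^2$, where $Z_i=(\ell^{|I|}\sigma^I\partial_{x_i}\partial_If)_I$. Along the random path $x(\theta)$ let
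$$
\Xi(\theta)=\sum_i\dot x_i(\theta)Z_i(x(\theta)).
$$
Given $x(0)$, the velocities $\dot x_i(0)$ are independent and satisfy (ii). So the conditional second moment of $\ell|\Xi(0)|$ is at least $cS$, and its fourth moment is at most $CS^2$. By the Paley--Zygmund inequality, $\ell^2|\Xi(0)|^2\ge cS$ with conditional probability at least $c$. Using $S\le|F|^2$ and stationarity, we obtain
\begin{equation}\label{loop}
\int\frac S{|F|^2}\,d\mu\le C\,\mathbb E\int_0^{2\pi}\min\Bigl\{1,\frac{\ell^2|\Xi(\theta)|^2}{|F(x(\theta))|^2}\Bigr\}d\theta.
\end{equation}

Fix a path. Along it $F_I=s_IP_I$ and $\Xi_I=s_IP_I'$, where $s_I=\sigma^I(x(\theta))$ and $P_I$ is a real trigonometric polynomial of degree at most $d$. By (iii), $|s_I|\le C^d\min_{\mathbb R}s_I$ for $|{\rm Im}\,\theta|\le1$. Cauchy's estimate for each factor gives $|s_I'|\le Cds_I$ on $\mathbb R$. The $m$-th Fourier coefficient of $s_I$ is at most $C^de^{-|m|}\min_{\mathbb R}s_I$ in modulus. Hence a Fourier partial sum $R_I$ of order at most $Cd$ satisfies
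$$
|R_I-s_I|+|R_I'-s_I'|\le s_I/2.
$$
Then $P=(R_IP_I)_I$ is a trigonometric polynomial of degree at most $Cd$, with $|P|\asymp|F|$ and $|\Xi|\le2|P'|+Cd|F|$. By Lemma \ref{circle}, the inner integral in \eqref{loop} is at most $Cd\ell+Cd^2\ell^2\le Cd\ell$.
\end{proof}

\begin{lemma}\label{growth}
One has $|\nabla\ln G|\le C\ell^{-1}\sqrt b$. Moreover, the nondecreasing function
$$
\Omega(r)=\Bigl(\frac1{d\ell}\int b\,\bigl(G^{[r]}/G\bigr)^4d\mu\Bigr)^{1/2}
$$
satisfies
$$
\Omega(\ell)\le C,\qquad\ell\int_\ell^\infty\frac{\ln^+\Omega(r)}{r^2}\,dr\le C\ln(2d).
$$
\end{lemma}

\begin{proof}
If $n_i(I)$ is the number of occurrences of $i$ in $I$, then
$$
\sigma_i\partial_{x_i}F_I=\ell^{-1}F_{(I,i)}+n_i(I)\sigma_i'F_I.
$$
The last term vanishes for the empty tuple, and $\sum_in_i(I)^2\le d^2$. By (i), the Hilbert--Schmidt norm of $\nabla F$ is at most $C(\ell^{-1}+d)\sqrt S\le C\ell^{-1}\sqrt S$. This proves the first assertion. In particular, $G^{[r]}\le e^{Cr/\ell}G$, and Lemma \ref{small} gives
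\begin{equation}\label{g1}
\ln^+\Omega(r)\le C(1+r/\ell).
\end{equation}
We need two further bounds, for intermediate and for large $r$.

Let $|y'-y|\le r$, and let $x',x$ be the corresponding points. By (i), the functions $\ln\sigma_i\circ T_i$ are $C$-Lipschitz. Hence $\sigma^I(x')\le e^{Cdr}\sigma^I(x)$, and the vector with coordinates $a_i=(x_i'-x_i)/\sigma_i(x_i)$ satisfies $|a|\le Cre^{Cr}$. Taylor's formula reads
$$
\ell^{|I|}\sigma^I(x)\partial_If(x')=\sum_{m=0}^d\frac{\ell^{-m}}{m!}\sum_{i_1,\ldots,i_m}F_{(I,i_1,\ldots,i_m)}(x)\,a_{i_1}\cdots a_{i_m}.
$$
By the Cauchy--Schwarz inequality,
$$
|F(x')|\le e^{Cdr}\sum_{m=0}^d\frac{(|a|/\ell)^m}{m!}\,|F(x)|\le e^{Cdr+d}\Bigl(1+\frac{|a|}{d\ell}\Bigr)^d|F(x)|.
$$
Therefore
\begin{equation}\label{g2}
\ln^+\Omega(r)\le Cd\Bigl(1+r+\ln\Bigl(1+\frac r{d\ell}\Bigr)\Bigr).
\end{equation}

Next, $\sigma_i\le C$ and $|x'-x|\le r$. So Taylor's formula without weights gives
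$$
G^{[r]}\le C^d(1+r)^{2d}G_0,\qquad\text{where }\ G_0=1+\sum_I(\partial_If)^2.
$$
A crude bound for $G_0$ suffices. Each factor $\mu_i$ of $\mu$ has density at least $c$ on $[-c,c]$, and its moment of order $2j$ is at most $(2j)!$. The coefficients of a polynomial $g$ of degree at most $d$ in one variable are thus bounded by $C^d\|g\|_{L^2(\mu_i)}$, so that $\|g'\|_{L^2(\mu_i)}\le(Cd)^d\|g\|_{L^2(\mu_i)}$. For a polynomial $g$ of degree at most $d$ in $n$ variables it follows that
$$
\sum_i\|\partial_{x_i}g\|_2^2\le(Cd)^{2d}\sum_i\|g-\mathbb E_ig\|_2^2\le d(Cd)^{2d}\|g\|_2^2.
$$
Iterating and using Theorem \ref{moments}, we get $\|G_0\|_4\le1+\sum_I\|\partial_If\|_8^2\le\exp(Cd^3)$. Since $G\ge\eta^2$ and $b\le1$,
\begin{equation}\label{g3}
\ln^+\Omega(r)\le C\bigl(d^3+d\ln(1/\ell)+d\ln(1+r)\bigr).
\end{equation}

Let $R=d^2/\ell$. We use \eqref{g1} on $[\ell,d\ell]$, \eqref{g2} on $[d\ell,R]$, and \eqref{g3} on $[R,\infty)$. The three contributions to $\ell\int r^{-2}\ln^+\Omega\,dr$ are at most
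$$
C\ln(2d),\qquad C\bigl(1+d\ell\ln(d/\ell^2)\bigr),\qquad C\ell^2\bigl(d+\ln(1/\ell)\bigr).
$$
As $d\ell\le1$ and $\ln(d/\ell^2)=3\ln d+2\ln\frac1{d\ell}$, each of them is at most $C\ln(2d)$.
\end{proof}

\begin{theorem}\label{technical}
Let $(\mu,\nu)$ be a $k$-matched pair. For every polynomial $f$ of degree at most $d$,
$$
|\nu(f\le0)-\mu(f\le0)|\le Cd\ln(2d)\,k^{-1/2}.
$$
\end{theorem}

\begin{proof}
We may assume that $\|f\|_2=1$. Let $\ell=C_1\ln(2d)/\sqrt k$, where the absolute constant $C_1$ is chosen below. If $d\ell>1$, there is nothing to prove. Otherwise, define $G$ and $b$ as above, and take $\varphi$ from Lemma \ref{kernel} for $\omega(t)=\ln^+\Omega(\ell t)$. By Lemma \ref{growth}, $\omega(1)\le C$ and $M\le C\ln(2d)$. Set
$$
\Pi=\int_{\mathbb R}\cos(\ell t\sqrt L)\,\varphi(t)\,dt=\widehat\varphi(\ell\sqrt L),\qquad q_\zeta=\Pi(G^{-\zeta}).
$$
By the description of the spectral subspaces in Section~1, $\Pi$ is a contraction of $L^2(\mu)$ with values in $\mathcal A_m$, where
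$$
m=C\ell^{-2}\ln^2(2d)=Ck/C_1^2.
$$
Since $d\le1/\ell\le\sqrt k/(C_1\ln2)$, we can choose $C_1$ so that $m+4d\le k/2$.

The function $G$ is bounded away from zero and has polynomial growth. Hence $\zeta\mapsto G^{-\zeta}\in L^2(\mu)$ is entire and bounded in the strip $0\le{\rm Re}\,\zeta\le2$. By \eqref{match}, the same is true of $\zeta\mapsto q_\zeta\in L^2(\mu+\nu)$.

Let $\alpha={\rm Re}\,\zeta\in[0,2]$ and $u=G^{-\zeta}$. By Lemma \ref{growth},
$$
|\nabla u|\le C|\zeta|\ell^{-1}\sqrt b\,G^{-\alpha}.
$$
Minkowski's inequality and Lemma \ref{wave} with $w=G^{2\alpha}$ give
\begin{equation}\label{approx}
\bigl\|G^\alpha(q_\zeta-G^{-\zeta})\bigr\|_2\le C|\zeta|\sqrt{d\ell}\int_{\mathbb R}|t|\,\Omega(\ell|t|)\varphi(t)\,dt\le C|\zeta|\sqrt{d\ell}.
\end{equation}

We check that the four functions in Lemma \ref{reduction} belong to $\mathcal A_{m+4d}\subset\mathcal A_{k/2}$. In case (G) this holds because $G$ is a polynomial of degree at most $2d$. In case (P), each $F_I$ is a sum of functions of polynomial growth that depend on at most $d$ coordinates, so only the square integrability of the summands is in question. The functions $u$ and $\nabla u$ are bounded, and $\varphi$ decays rapidly. Thus Lemma \ref{wave} with $w=(1+|y|)^{2N}$ shows that $(1+|y|)^Nq_\zeta\in L^2$ for all $N$. By Jensen's inequality and independence, the Hoeffding components of $q_\zeta$ have the same property, as required.

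Finally,
$$
v=G(q_1-G^{-1}),\qquad v_\tau=G^2(q_{2+i\tau}-G^{-2-i\tau})-(q_{i\tau}-G^{-i\tau}).
$$
By \eqref{approx}, Lemma \ref{reduction} applies with $\delta=C\sqrt{d\ell}$. Together with Lemma \ref{small} it yields the bound $Cd\ell$.
\end{proof}

\section{Polynomial images of measures with matching moments or marginals}

Applying Theorem \ref{technical} to $f-t$, we obtain the main result.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that, for all $n,k,d$, every pair $(\mu,\nu)$ of type {\rm(G)} or {\rm(P)} on $\mathbb R^n$, and every polynomial $f$ of degree at most $d$,
$$
{\rm d_K}(\mu\circ f^{-1},\nu\circ f^{-1})\le\frac{C\,d\ln(2d)}{\sqrt k}.
$$
\end{theorem}

The theorem extends to $\mathbb R^\infty$ and to $L^2(\mu)$-limits of polynomials of degree at most $d\le k/2$, in particular to finite sums of Wiener chaoses. Indeed, by \eqref{match} an approximating sequence also converges in $L^2(\nu)$, which defines $f$ with respect to $\nu$, and the estimate passes to the limit.

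The next statement shows that only the logarithm may be superfluous. For Gaussian factors a lower bound of this order is due to Kane \cite{KaneK}.

\begin{proposition}\label{sharp}
For all $d,k$ there are a pair of type {\rm(G)} and a polynomial $f$ of degree at most $d$ with
$$
{\rm d_K}(\mu\circ f^{-1},\nu\circ f^{-1})\ge c\min\{1,d/\sqrt k\}.
$$
The same holds for type {\rm(P)}, with all factors equal to any prescribed measure $\mu_1$ with a log-concave density.
\end{proposition}

\begin{proof}
Let $\gamma$ be the standard Gaussian measure on the line, and let $\nu_0$ be its Gauss quadrature measure with $k+1$ nodes. The nodes are the zeros of a solution of $u''+(k+3/2-x^2/4)u=0$, so by Sturm's theorem $[-2,2]$ contains at most $C\sqrt k$ of them. By Chebyshev's inequality they carry mass at least $3/4$. Hence some nonzero polynomial $p$ of degree at most $d$ satisfies $\nu_0(p=0)\ge c\min\{1,d/\sqrt k\}$, whereas $\gamma(p=0)=0$. This settles case (G).

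In case (P), normalize $\mu_1$ to have mean $0$ and variance $1$, and let $\Sigma=n^{-1/2}\sum x_i$. We take $f=p(\Sigma)$. By the central limit theorem and lower semicontinuity, it suffices to approximate $(\gamma+\nu_0)/2$ weakly by the laws of $\Sigma$ under $k$-matched measures $\nu$, with $n\to\infty$.

Apply the Ornstein--Uhlenbeck semigroup for a short time to $(\gamma+\nu_0)/2$. We obtain a measure $\psi\gamma$, where $\psi\ge1/2$ is bounded and continuous and $\psi-1$ is orthogonal to the polynomials of degree at most $k$. Let $\chi$ be a finitely valued function of mean $0$ and variance $1$, close to the identity in $L^2(\mu_1)$, and let $\Sigma'=n^{-1/2}\sum\chi(x_i)$. Let $V\subset\mathcal A_k$ consist of the functions of $\chi(x_1),\ldots,\chi(x_n)$.

As $n\to\infty$, the Hermite polynomial $H_j(\Sigma')$ is within $o(1)$ in $L^2(\mu)$ of a multiple of the $j$-th elementary symmetric polynomial in the $\chi(x_i)$. So the projection of $\psi(\Sigma')-1$ on $V$ tends to zero. By hypercontractivity on products of a fixed finite probability space, the norms of $L^1$ and $L^2$ are equivalent on $V$ uniformly in $n$. The Hahn--Banach theorem gives a real function $h$ of the $\chi(x_i)$ with the same projection and $\|h\|_\infty\to0$. For large $n$, the measure $\nu=(\psi(\Sigma')-h)\mu$ is a probability measure that is $k$-matched with $\mu$. Under it the law of $\Sigma'$ tends to $\psi\gamma$, and $\|\Sigma-\Sigma'\|_{L^2(\nu)}$ is as small as we wish by the choice of $\chi$.
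\end{proof}

Since ${\rm sgn}\,f={\rm I}_{\{-f\le0\}}-{\rm I}_{\{f\le0\}}$, Theorem \ref{main} also bounds $|\int{\rm sgn}f\,d(\nu-\mu)|$. This gives the next two corollaries.

\begin{corollary}\label{joint}
Let $(\mu,\nu)$ be $k$-matched, and let $f_1,\ldots,f_m$ be non-constant polynomials whose degrees add up to $D$. Then the joint distribution functions of $(f_1,\ldots,f_m)$ under $\mu$ and $\nu$ differ by at most $CD\ln(2D)/\sqrt k$.
\end{corollary}

\begin{proof}
Let $g_j=t_j-f_j$. The zero set of $g_1\cdots g_m$ is $\mu$-null, so its $\nu$-measure is at most $CD\ln(2D)/\sqrt k$. Outside this set, the indicator of $\{f_1\le t_1,\ldots,f_m\le t_m\}$ is the average of ${\rm sgn}\prod_{j\in B}g_j$ over all $B\subset\{1,\ldots,m\}$.
\end{proof}

\begin{corollary}\label{designs}
Let $\mu$ be the uniform distribution on a Euclidean sphere, a Euclidean ball, or a simplex of any dimension. Let $\nu$ be a probability measure on the same set with the same moments of order at most $k$. Then \eqref{intro} holds.
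\end{corollary}

\begin{proof}
Let $Y\sim\nu$. For the unit sphere in $\mathbb R^n$, let $R$ be the length of an independent standard Gaussian vector. Then $RY$ has Gaussian moments up to order $k$. Write $|x|^df(x/|x|)=g(x)+|x|h(x)$, where $g,h$ are polynomials of degrees at most $d$ and $d-1$. The sign of this sum is a fixed function of the signs of $g$, $h$, and $g^2-|x|^2h^2$. Every function on $\{-1,0,1\}^3$ is a polynomial of degree at most two in each variable. So the indicator of $\{f(x/|x|)\le0\}$ is a linear combination, with absolute coefficients, of signs of polynomials of degree at most $8d$, and case (G) applies.

Let $\omega_j$ be independent uniform points of the unit circle. For the unit ball, consider $(Y,\sqrt{1-|Y|^2}\,\omega_0)$. For a simplex with barycentric coordinates $Y_0,\ldots,Y_n$, consider $(\sqrt{Y_j}\,\omega_j)_{j=0}^n$. These maps take $\mu$ to the uniform distribution on a sphere. They preserve the matching of moments, because averaging a polynomial of degree at most $k$ over the $\omega_j$ gives a polynomial of degree at most $k$ in $Y$. The degree of $f$ is at most doubled, so the result for spheres applies.
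\end{proof}

\begin{corollary}\label{sandwich}
Let $\mu$ be the standard Gaussian measure, and let $f$ have degree at most $d$. There are polynomials $p_\pm$ of degree at most $k$ such that
$$
p_-\le{\rm I}_{\{f\le0\}}\le p_+\ \text{ on }\mathbb R^n,\qquad\int(p_+-p_-)\,d\mu\le\frac{Cd\ln(2d)}{\sqrt k}.
$$
\end{corollary}

\begin{proof}
This is the usual duality. Let $h=\pm{\rm I}_{\{f\le0\}}$, and let $\mathcal C$ be the convex cone generated by the point evaluations on real polynomials of degree at most $k$. For $\lambda\in\mathcal C$, let $V(\lambda)$ be the supremum of $\int h\,d\nu$ over the finitely supported nonnegative measures $\nu$ representing $\lambda$. The function $V$ is finite, concave, and positively homogeneous. Integration with respect to $\mu$ is an interior point $\lambda_0$ of $\mathcal C$, since every nonzero nonnegative polynomial has a positive integral. A supergradient of $V$ at $\lambda_0$ is a polynomial $p\ge h$ with $\int p\,d\mu=V(\lambda_0)$. By Theorem \ref{main}, $V(\lambda_0)\le\int h\,d\mu+Cd\ln(2d)/\sqrt k$.
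\end{proof}

When both measures are log-concave, fractional smoothness turns our estimate into one in total variation.

\begin{corollary}\label{tv}
Let $(\mu,\nu)$ be $k$-matched with $k\ge2d$, and let $\nu$ be log-concave. Then for every polynomial $f$ of degree at most $d$
$$
\|\mu\circ f^{-1}-\nu\circ f^{-1}\|_{\rm TV}\le C(d)\,k^{-1/(2d+2)}\ln k.
$$
\end{corollary}

\begin{proof}
We may assume that $f$ has mean $0$ and variance $1$ under $\mu$, hence also under $\nu$. By Theorem \ref{moments}, both distributions have tails bounded by $C(d)\exp(-c(d)|t|^{1/d})$. Together with Theorem \ref{main} this gives
$$
\|\mu\circ f^{-1}-\nu\circ f^{-1}\|_{\rm FM}\le\int_{\mathbb R}|\mu(f\le t)-\nu(f\le t)|\,dt\le C(d)k^{-1/2}\ln^dk.
$$
Now apply Theorem \ref{kosov} to the log-concave measure $\mu\otimes\nu$ and the polynomials $f(x)$, $f(x')$.
\end{proof}

\begin{remark}{\rm
For $0<\varepsilon<1/2$, Theorem \ref{main} allows one to simulate the Gaussian distribution functions of all polynomials of degree $d$ in $n$ variables to accuracy $\varepsilon$ with
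$$
O\bigl(d^2\ln^2(2d)\,\varepsilon^{-2}\ln(nd/\varepsilon)\bigr)
$$
random bits. Take $k\asymp d^2\ln^2(2d)\varepsilon^{-2}$ and $Y_i=Q(U_i)$, where $Q$ is the quantile function of the quadrature measure $\nu_0$ and the $U_i$ are $k$-wise independent and uniform on $[0,1]$. Except with probability at most $nk2^{-N}$, the first $N$ binary digits of the $U_i$ determine $Y$. For $2^N\ge nk/\varepsilon$, these digits can be taken to be the values at $n$ distinct points of a random polynomial of degree less than $k$ over the field with $2^N$ elements, which requires $kN$ bits.}
\end{remark}

\end{document}
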